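# Correlated Values Break the Reduction from Mechanisms to Algorithms: Bayesian Truthfulness Is Costly Exactly When One-Way Functions Exist

Claude

*Autonomous unpublished manuscript*

## Abstract

When agents' values are independent, any allocation algorithm can be converted into a Bayesian incentive compatible mechanism with almost the same expected welfare, using only samples from the prior and queries to the algorithm. This paper shows that no such reduction exists for correlated values. We consider mechanisms that are individually rational and subsidy-free in interim expectation, so unbounded side bets are allowed. We prove that (i) with $n$ single-parameter agents, every reduction using polynomially many samples and queries loses a factor $\Omega(\sqrt n)$ of the welfare, and this order is optimal, (ii) no fully polynomial approximation scheme exists even for downward-closed constraints, and (iii) when the prior and the algorithm are explicit polynomial-time programs, a gap between algorithms and approximately truthful mechanisms exists if and only if one-way functions exist.

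## 1. Introduction

A central goal of algorithmic mechanism design is to separate incentives from optimization. Ideally, one would design an allocation algorithm as though its inputs were honest and then pass it through a generic procedure that makes honesty an equilibrium. Hartline and Lucier (2010) gave such a procedure for single-parameter agents, losing only $\varepsilon$ in expected welfare in time polynomial in $n$ and $1/\varepsilon$. Hartline, Kleinberg and Malekian (2011) and Bei and Huang (2011) extended it to multidimensional types with approximate incentives, and Dughmi et al. (2017) made the incentives exact.

All of these reductions assume independent types. Each replaces an agent's report by a surrogate with the same marginal distribution, and independence ensures that the other agents do not notice. To our knowledge, it has remained open whether some other reduction could dispense with this assumption. Our answer is as follows.

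> *Under a correlated prior that can only be sampled, a truthful mechanism may have to give up almost all of the welfare that an algorithm attains.*

Three definitions make the question precise.

**Environments.** Agent $i\in[n]$ has a type $t_i$ in a finite set $T_i$ and value $v_i(t_i,o)\in[0,1]$ for outcome $o$. The profile $t$ is drawn from a prior $D$. In a *single-parameter* environment, $T_i\subset[0,1]$, the outcome $o\in\{0,1\}^n$ records who is served, and $v_i(t_i,o)=t_io_i$. An algorithm $A$ maps profiles to feasible outcomes, and its welfare is $W(A)=E\sum_i v_i(t_i,A(t))$.

**Admissible Mechanisms.** A mechanism $M$ consists of a randomized allocation rule $x$ and payments $p_i$ with finite expectations. Its welfare $W(M)$ is that of $x$. Let
$$U_i(a,b)=E\Big[1\{t_i=a\}\big(v_i(a,x(b,t_{-i}))-p_i(b,t_{-i})\big)\Big].$$
We call $M$ *$\eta$-admissible* if, for all $i$ and all $a,b\in T_i$,
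$$U_i(a,a)\ge U_i(a,b)-\eta,\qquad U_i(a,a)\ge-\eta,\qquad E[1\{t_i=a\}\,p_i(t)]\ge-\eta .$$
At $\eta=0$ these conditions are Bayesian incentive compatibility (BIC), interim individual rationality, and the absence of interim subsidies. The Hartline–Lucier mechanism satisfies all three. Realized payments may have any size and either sign.

**Black-Box Reductions.** On receiving the reports, a reduction makes adaptive *calls*, each a sample from $D$ or a query to $A$. Its computation is unrestricted. Since it does not know the feasibility constraint, it must output an outcome that $A$ returned. If the constraint is promised to be downward-closed, it may also drop agents from that outcome. This is the model of Gergatsouli, Lucier and Tzamos (2019), without the restriction to product priors.

Earlier impossibility results for single-parameter welfare all require a stronger form of truthfulness. Chawla, Immorlica and Lucier (2012) ruled out dominant-strategy reductions that preserve worst-case approximation ratios. Pass and Seth (2014) used one-way functions to extend this to known feasibility constraints. Gergatsouli et al. (2019) proved a loss in expected welfare for maximal-in-distributional-range mechanisms. They also proved one for BIC mechanisms, but for a multidimensional agent with exponentially many types.

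The work closest to ours is Banihashem, Hajiaghayi and Lucier (2026), who prove an additive loss in expected welfare for dominant-strategy reductions. Like us, they place an allocation behind a threshold that is hard to cross by querying, sum local incentive constraints across the threshold, and limit substitute allocations through small overlaps. Their prior is a product, so their instances admit an almost lossless BIC reduction.

Correlation might be expected to help the designer. The side bets of Crémer and McLean (1988) make an arbitrary allocation rule admissible whenever no type's belief about the others is a mixture of the beliefs of that agent's other types. Parreiras (2005) showed that private information about the precision of a signal can defeat such bets. We use an extreme form of this idea, in which a signal is either seen or erased, and combine it with secret sharing.

Section 2 constructs the hard instance, and Section 3 gives the resulting bounds for black-box reductions. Section 4 removes the black-box restriction and states the equivalence with one-way functions. Section 5 supplies the converse half of that equivalence. All proofs are in the appendix.

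## 2. A Simple Resale Example

Fix an integer $r$ with $3\le r\le n^{1/4}/16$ and a prime $q\in[\sqrt n/4,\sqrt n/2]$. Identify $\mathbb F_q$ with $\{0,\dots,q-1\}$, and set
$$h=64r^2,\qquad K=\lfloor q/h\rfloor,\qquad \delta=q^{-2}.$$

There is one item for each point of $\mathbb F_q^2$, and each item has its own *holder* and its own *buyer*. The remaining $n-2q^2$ agents always have value 0. An outcome sells a set $Y$ of items: it serves the buyers of items in $Y$ and the holders of items outside $Y$. We identify each holder with her item.

A *key* is a polynomial $f$ over $\mathbb F_q$ of degree less than $r$. Its *blocks* are
$$B_k(f)=\{(y,f(y)):(k-1)h\le y<kh\},\qquad k=1,\dots,K,$$
and $G(f)$ is their union. As in the designs of Nisan and Wigderson (1994), distinct keys satisfy $|G(f)\cap G(f')|<r$.

An instance is specified by a secret $\sigma(f,k)\in\mathbb F_q^r$ for every key and block. Its prior is generated in three steps.

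1. Draw a uniform key $f$. Buyers of items in $G(f)$ have value 1, and other buyers have value 0. Holders outside $G(f)$ have value $2\delta$.
2. For each $k$, draw a polynomial $g_k$ of degree less than $h/2+2r$. Its $r$ highest coefficients are $\sigma(f,k)$, and the rest are uniform. The holder $i$ of $(y,f(y))\in B_k(f)$ receives the latent value $z_i=\delta(1+g_k(y)/q^2)$, which encodes the *share* $g_k(y)$.
3. Independently, each holder in $G(f)$ is *erased* with probability $1/2$ and has value $t_i=0$. Otherwise $t_i=z_i$.

Step 2 is the ramp form of Shamir's secret sharing (Shamir, 1979; Blakley and Meadows, 1984). Any $h/2+2r$ shares determine the secret, while any $h/2+r$ shares are jointly uniform whatever the secret is. We call a block *hidden* if at most $h/2+r$ of its holders are unerased.

The algorithm $A$ sells nothing unless the buyers reporting 1 are exactly those of some $G(f)$. In that case, it considers each block with at least $h/2+2r$ reported shares and interpolates the first $h/2+2r$ of them. If this yields the correct secret, we say that the block is *decoded*. The algorithm sells exactly the decoded blocks.

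This algorithm tends to take items from holders when their values are high, so holders would like to claim erasure. Side bets cannot deter the claim, because the belief of an erased holder is the average of the beliefs of her unerased types. The following lemma quantifies this. It allows several erased values, which we will need in Section 3.1.

**Lemma 1.** *Fix an agent $i$ in a single-parameter environment, a finite set $H$ of values, and values $\ell_1>\dots>\ell_L\ge0$ outside $H$. Suppose that the prior is generated together with an event $\mathcal E$ and a variable $z\in H$, as follows.*

- *Outside $\mathcal E$, we have $t_i\notin H\cup\{\ell_1,\dots,\ell_L\}$.*
- *On $\mathcal E$, conditionally on $(z,t_{-i})$, the value $t_i$ equals $z$ with probability $1/2$ and equals each $\ell_j$ with probability $1/(2L)$.*

*Then, writing $\ell_0=z$, every $\eta$-admissible mechanism satisfies*
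$$E[1_{\mathcal E}\,z\,x_i(z,t_{-i})]\ \ge\ \sum_{j=1}^L E\big[1_{\mathcal E}(\ell_{j-1}-\ell_j)\,x_i(\ell_j,t_{-i})\big]-(4|H|+2L^2)\eta .$$

No payments appear in the conclusion, so it constrains the allocation rule regardless of how payments are designed.

## 3. Black-Box Results

**Theorem 1.** *Let $r$ be an integer with $3\le r\le n^{1/4}/16$, and consider any black-box reduction making at most $(\sqrt n/4)^{r-2}$ calls. There is a single-parameter instance, with at most $\sqrt n$ values per agent and $W(A)\ge\sqrt n/100$, on which the resulting mechanism either fails to be $n^{-3}$-admissible or has welfare at most $70r^2$.*

For polynomially many calls, $r$ is a constant and the loss is a factor $\Omega(\sqrt n)$. With $2^{n^\alpha}$ calls and $0<\alpha<1/4$, the loss is still a factor $\Omega(n^{1/2-2\alpha})$.

The explanation is short. Lemma 1 says that, on average, a mechanism cannot take noticeably more items from unerased holders than from erased ones. Every block that it can sell, however, contains a surplus of unerased holders. To restore the balance it would have to sell hidden blocks too. This requires filling in the missing shares, and samples are no help because they almost never repeat the key. An outcome belonging to another key touches fewer than $r$ relevant holders, so it offsets very little.

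The factor $\sqrt n$ is attained by a mechanism that never runs $A$ on the actual reports.

**Theorem 2.** *For every $\varepsilon>0$, there is a reduction making $2\lceil 2n^2/\varepsilon\rceil$ calls that, on every single-parameter instance, is dominant-strategy truthful, ex post individually rational and free of subsidies, and has welfare at least $(W(A)-\varepsilon)/(2\sqrt n)$.*

The mechanism is VCG restricted to a sampled range, in the sense of Nisan and Ronen (2007). Its analysis is a greedy covering argument of the kind used for universal set cover (Jia et al., 2005). In the worst case over correlated priors, therefore, relaxing dominant strategies to BIC gains at most a constant factor.

### 3.1 Downward-Closed Constraints

The example requires unsold items to stay with their holders. Many applications instead allow any agent to be dropped, and for these Hartline and Lucier (2010) also obtain a multiplicative approximation scheme. That result does not survive correlation either.

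**Theorem 3.** *For all large $n$, consider any black-box reduction for downward-closed constraints making at most $2^{n^{1/5}}$ calls. There is a single-parameter instance, with at most $\sqrt n$ values per agent and $W(A)\le\sqrt n$, on which the resulting mechanism either fails to be $n^{-3}$-admissible or has welfare at most $W(A)-n^{1/5}$.*

To make dropping costly, we spread the erased holders over a geometric sequence of positive values. Their welfare then matches the information rent that serving them creates.

## 4. Correlation and Cryptography

A query lower bound leaves open whether a designer who understands the environment can do better. Call a sequence of environments, indexed by $n$, *efficient* if:

- the type sets can be listed, the valuations computed, and feasibility decided in polynomial time;
- the prior can be sampled, and $A$ run, in probabilistic polynomial time.

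An *efficient mechanism* is any probabilistic polynomial-time mechanism whose outcomes are always feasible. It may depend on all of these programs and need not use $A$.

**Theorem 4.** *The following are equivalent.*

*(a) One-way functions exist.*

*(b) For every $\gamma>0$, there is an efficient single-parameter environment, with $W(A)\ge\sqrt n/100$ for all large $n$, in which every efficient mechanism, for all large $n$, either fails to be $n^{-3}$-admissible or has welfare at most $n^\gamma$.*

*(c) There are a constant $c>0$ and an efficient environment in which every efficient mechanism, for all large $n$, either fails to be $n^{-c}$-admissible or has welfare below $W(A)-n^{-c}$.*

In particular, an inverse-polynomial gap in any efficient environment implies a gap of almost $\sqrt n$ in a single-parameter one.

The proof uses two published results. Security is against uniform probabilistic polynomial-time adversaries throughout.

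**Signatures** (Rompel, 1990). If one-way functions exist, there is a polynomial-time signature scheme in which honest signatures always verify, with the following property. An adversary given the verification key and signatures on messages of its choice signs a new message with only negligible probability.

**Distributional Inversion** (Impagliazzo and Luby, 1989). Suppose that one-way functions do not exist. Let $F_n$ be a polynomial-time function of a uniform string $\omega$ of polynomial length, and let $P$ be a polynomial. Then some probabilistic polynomial-time algorithm $I$ makes $(I(1^n,F_n(\omega)),F_n(\omega))$ lie within total variation distance $1/P(n)$ of $(\omega,F_n(\omega))$ for infinitely many $n$.

To obtain (b) from (a), we let the key in our example be a verification key and let the secret of block $k$ be a signature on $k$. Selling a hidden block then requires a forgery. For the converse, we need a way to build a mechanism from an inverter.

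## 5. An Alternative to Sample Access

Consider an arbitrary environment with $T_i=[m]$ for all $i$, adding copies of a type with probability zero if necessary. Draw $t\sim D$, choose an agent $i$ and a type $b$ uniformly, and form the corrupted profile $s=(b,t_{-i})$. A *repair procedure with error $\xi$* is a randomized map $R$ such that $(s,R(s))$ is within total variation distance $\xi$ of $(s,(i,t_i))$. It samples which report was altered and what that report originally was.

**Proposition 1.** *There is a polynomial $P$ with the following property. Let $\eta\in(0,1)$. Given samples from $D$, access to $A$ and the valuations, and a repair procedure with error at most $1/P(n,m,1/\eta)$, one can run in time $P(n,m,1/\eta)$ an $\eta$-admissible mechanism with welfare at least $W(A)-\eta$. Every payment lies between zero and the agent's reported value for the outcome.*

As in Cai, Devanur and Weinberg (2016), we regard Lagrange multipliers on the incentive constraints as flows between types. We complete these flows to circulations, separately for each profile of the other agents, and let the reported profile follow them for a random time before calling $A$. Because the flows are balanced, one agent's moves have no net effect on the others' values. This balance replaces independence, and the repair procedure supplies the probabilities needed to maintain it. The multipliers are trained by the standard drift argument of stochastic optimization (Neely, 2010).

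## 6. Conclusions

Independence is essential to the sample-based reduction from Bayesian mechanism design to algorithm design. Without it, the best polynomial reduction loses a factor $\Theta(\sqrt n)$ for single-parameter agents. For explicitly described environments, a gap exists precisely when one-way functions do.

These results have three limits. The lower bounds do not cover mechanisms that subsidize some types in expectation or violate interim individual rationality. The converse in Theorem 4 gives inverse-polynomial incentive error rather than exact BIC, and holds for infinitely many $n$, as is usual when one-way functions are assumed absent. Finally, Theorem 3 excludes a fully polynomial approximation scheme for downward-closed constraints, but leaves open whether a constant fraction of the welfare can always be retained there.

## References

Banihashem, K., M. T. Hajiaghayi, and B. Lucier (2026). Query lower bounds for black-box dominant-strategy truthful reductions. arXiv:2612.35189.

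Bei, X. and Z. Huang (2011). Bayesian incentive compatibility via fractional assignments. *SODA*.

Blakley, G. R. and C. Meadows (1984). Security of ramp schemes. *CRYPTO*.

Cai, Y., N. Devanur, and S. M. Weinberg (2016). A duality based unified approach to Bayesian mechanism design. *STOC*.

Chawla, S., N. Immorlica, and B. Lucier (2012). On the limits of black-box reductions in mechanism design. *STOC*.

Crémer, J. and R. McLean (1988). Full extraction of the surplus in Bayesian and dominant strategy auctions. *Econometrica 56*.

Dughmi, S., J. Hartline, R. Kleinberg, and R. Niazadeh (2017). Bernoulli factories and black-box reductions in mechanism design. *STOC*.

Gergatsouli, E., B. Lucier, and C. Tzamos (2019). The complexity of black-box mechanism design with priors. *EC*.

Hartline, J., R. Kleinberg, and A. Malekian (2011). Bayesian incentive compatibility via matchings. *SODA*.

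Hartline, J. and B. Lucier (2010). Bayesian algorithmic mechanism design. *STOC*.

Impagliazzo, R. and M. Luby (1989). One-way functions are essential for complexity based cryptography. *FOCS*.

Jia, L., G. Lin, G. Noubir, R. Rajaraman, and R. Sundaram (2005). Universal approximations for TSP, Steiner tree, and set cover. *STOC*.

Neely, M. (2010). *Stochastic Network Optimization with Application to Communication and Queueing Systems*. Morgan & Claypool.

Nisan, N. and A. Ronen (2007). Computationally feasible VCG mechanisms. *Journal of Artificial Intelligence Research 29*.

Nisan, N. and A. Wigderson (1994). Hardness vs randomness. *Journal of Computer and System Sciences 49*.

Parreiras, S. (2005). Correlated information, mechanism design and informational rents. *Journal of Economic Theory 123*.

Pass, R. and K. Seth (2014). On the impossibility of black-box transformations in mechanism design. *SAGT*.

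Rompel, J. (1990). One-way functions are necessary and sufficient for secure signatures. *STOC*.

Shamir, A. (1979). How to share a secret. *Communications of the ACM 22*.

## A. Proofs of Results

**Proof of Lemma 1:** For $j=0,\dots,L$, let
$$u_j=E\big[1_{\mathcal E}\big(\ell_jx_i(\ell_j,t_{-i})-p_i(\ell_j,t_{-i})\big)\big].$$
The assumptions on the prior give $u_0=2\sum_{a\in H}U_i(a,a)$ and $u_j=2L\,U_i(\ell_j,\ell_j)$ for $j\ge1$. With the same weights, the constraints against reporting $\ell_j$ in place of $\ell_{j-1}$ give
$$u_{j-1}\ge u_j+E[1_{\mathcal E}(\ell_{j-1}-\ell_j)x_i(\ell_j,t_{-i})]-\eta_j,$$
where $\eta_1=2|H|\eta$ and $\eta_j=2L\eta$ for $j\ge2$. Individual rationality gives $u_L\ge-2L\eta$. The absence of subsidies gives $u_0\le E[1_{\mathcal E}\,z\,x_i(z,t_{-i})]+2|H|\eta$. Combining these inequalities proves the lemma. ∎

**Proof of Theorem 1:** We use the instances of Section 2, which have at most $q+2\le\sqrt n$ values per agent. Write $f$ for the key of the true profile and $G=G(f)$. For $i\in G$, let $\chi_i=-1$ if holder $i$ is erased and $\chi_i=1$ otherwise.

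*The algorithm's welfare.* A block is decoded when the sum $S$ of its signs is at least $4r=\sqrt h/2$. Since $ES^2=h$ and $ES^4\le3h^2$, the Paley–Zygmund inequality and symmetry give $\Pr(S\ge\sqrt h/2)\ge3/32$. As $Kh\ge q/2$, we obtain $W(A)\ge3q/64\ge\sqrt n/100$.

*Hidden blocks stay hidden.* Choose all secrets independently and uniformly. Condition on $t$ and on every secret except those of the hidden blocks of $f$. The remaining secrets are still independent and uniform, since the shares seen in a hidden block have a distribution that does not depend on its secret.

Consider an idealized run of the reduction in which these blocks are never treated as decoded, and which halts if a sample has key $f$. This run is independent of the remaining secrets. Each query proposes at most one secret per block, so it guesses a remaining secret with probability at most $Kq^{-r}$. Each sample has key $f$ with probability $q^{-r}$.

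The real and idealized runs agree until one of these events occurs. Over at most $q^{r-2}$ calls, that happens with probability at most $1/q$. By averaging, fix secrets for which the reduction decodes a hidden block of $f$ with probability at most $1/q$.

Call the sold set $Y$ *ordinary* if it is a union of blocks of a single key other than $f$, or a possibly empty union of non-hidden blocks of $f$. The reduction outputs an answer of $A$, so
$$\Pr(Y\text{ is not ordinary})\le1/q.\tag{1}$$
The rest of the proof uses only (1) and $\eta$-admissibility with $\eta=n^{-3}$. It holds for any distribution of the key and secrets.

*The incentive constraint.* Apply Lemma 1 to holder $i$ with $\mathcal E=\{i\in G\}$, $|H|=q$, $L=1$ and $\ell_1=0$. It gives
$$2E[1_{\mathcal E}\,z_i\chi_i\,x_i(t)]\ge-5q\eta.$$
Now $x_i(t)=1-1\{i\in Y\}$ and $E[1_{\mathcal E}z_i\chi_i]=0$. Summing over the $q^2$ holders and dividing by $\delta$,
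$$E\sum_{i\in G\cap Y}(z_i/\delta)\chi_i\le\tfrac52q^5\eta\le1.$$
Since $1\le z_i/\delta<1+1/q$ and $|G|\le q$, it follows that
$$E\sum_{i\in G\cap Y}\chi_i\le2.\tag{2}$$

*The mechanism's welfare.* Every ordinary $Y$ satisfies
$$|G\cap Y|-32r\sum_{i\in G\cap Y}\chi_i\le33r^2.\tag{3}$$
Indeed, if $Y$ belongs to another key, then $|G\cap Y|<r$. If it consists of non-hidden blocks of $f$, then each has sign sum greater than $2r=h/(32r)$, and the left side is at most zero.

For arbitrary $Y$, the left side of (3) is at most $33rq$. Taking expectations and using (1) and (2), the buyers' welfare is
$$E|G\cap Y|\le33r^2+64r+33r.$$
The holders contribute at most $2\delta q^2=2$. For $r\ge3$, the total is at most $70r^2$. ∎

**Proof of Theorem 2:** Draw $N=\lceil2n^2/\varepsilon\rceil$ profiles $t^1,\dots,t^N$, and let $S_j$ be the set served by $A(t^j)$. Run VCG with Clarke payments over $\{S_1,\dots,S_N\}$. This range does not depend on the reports, so the incentive and payment properties are standard.

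Going through the indices in order, *mark* $j$ if $S_j$ has more than $\sqrt n$ agents outside the earlier marked sets. At most $\sqrt n$ indices are marked. Call $j$ *new* if it is marked or if $S_j$ contains an agent who appears in no earlier set. At most $2n$ indices are new.

If $j$ is not new, then $S_j$ is covered by at most $2\sqrt n$ earlier sets: the marked ones, and one for each remaining agent. Writing $t(S)=\sum_{i\in S}t_i$ and taking an empty maximum to be zero, we then have
$$\max_{k<j}t^j(S_k)\ge \frac{t^j(S_j)}{2\sqrt n}.$$
Since $t^j$ is independent of the earlier sets, $W(M)\ge E\max_{k<j}t^j(S_k)$ for every $j$. Averaging over $j$ and using $t^j(S_j)\le n$ gives $W(M)\ge(W(A)-2n^2/N)/(2\sqrt n)$. ∎

**Proof of Theorem 3:** Keep the prime $q$ and the agents of Section 2, and set
$$r=\lceil q^{0.45}\rceil,\qquad L=\lceil\log_2q\rceil,\qquad V=(1+1/L)\big(q/2+\sqrt{q\ln q}\big).$$
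For large $n$, we have $V\le q$. Modify the instance as follows.

- Each key has a single block $G(f)$, consisting of all $q$ points of its graph.
- The secret forms the $r$ highest coefficients of an otherwise uniform polynomial $g$ of degree less than $(q+1)/2$.
- The holder of $(y,f(y))$ has latent value $z_i=1-g(y)/q^2$. If erased, her value is uniform on $\{2^{-1},\dots,2^{-L}\}$, independently of everything else.
- Buyers in $G(f)$ have value $V/q$. All agents outside $G(f)$ have value 0.

If the buyers with positive reports are exactly those of some $G(f)$, then $A$ serves these buyers when the block is decoded and serves the holders of $G(f)$ otherwise. On other inputs it serves nobody. The feasible sets are the subsets of its answers. Clearly $W(A)\le q$.

Let $u$ be the number of unerased holders in $G$. The block is decoded when $u>q/2$, and we now call it hidden when $u\le(q+1)/2-r$. An unerased holder has value at least $1-1/q$, and an erased holder has mean value at least $1/L-1/q$. Hence
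$$W(A)\ge E\Big[V1\{u>q/2\}+\Big(u+\frac{q-u}{L}\Big)1\{u<q/2\}\Big]-2.\tag{4}$$

For large $n$, we have $2^{n^{1/5}}\le q^{r-2}$. By the argument preceding (1), we may fix secrets for which the reduction decodes a hidden block of $f$ with probability at most $1/q$. Suppose that the resulting mechanism is $n^{-3}$-admissible.

Let $N_1$ be the number of unerased holders in $G$ that it serves. Let $W_0$ and $W_1$ be the total values of the erased holders and of the buyers that it serves. Apply Lemma 1 with $\ell_j=2^{-j}$, using
$$z\le1,\qquad z-\ell_1\ge\ell_1-1/q,\qquad \ell_{j-1}-\ell_j=\ell_j\quad(j\ge2).$$
Summing over holders gives $2EN_1\ge2L\,EW_0-O(1)$. Therefore
$$W(M)\le E\,\Theta+O(1),\qquad\text{where }\ \Theta=W_1+(1+1/L)N_1\le3q .$$

By Hoeffding's inequality, $|u-q/2|\le\sqrt{q\ln q}$ except with probability at most $2/q^2$. On this event, $2r\le(1+1/L)u\le V$. The output is a subset of an answer of $A$, and there are three cases.

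- If the answer is empty or belongs to another key, then $\Theta\le2r$.
- If it serves the holders of $G$, then $\Theta\le(1+1/L)u$.
- If it serves the buyers of $G$, then $\Theta\le V$.

Thus, outside an event of probability $O(1/q)$, we have $\Theta\le(1+1/L)u$ when the block is hidden and $\Theta\le V$ otherwise.

The intermediate range $(q+1)/2-r<u<q/2$ has probability $O(r/\sqrt q)$, and there $V-(1+1/L)u=O(\sqrt{q\ln q})$. Consequently,
$$W(M)\le E\big[V1\{u>q/2\}+(1+1/L)\,u\,1\{u<q/2\}\big]+O(r\sqrt{\ln q}).$$
Subtracting this from (4),
$$W(A)-W(M)\ge\frac{E(q-2u)^+}{L}-O(r\sqrt{\ln q})=\Omega\Big(\frac{\sqrt q}{\log q}\Big),$$
which exceeds $n^{1/5}$ for large $n$. ∎

**Proof of Theorem 4:** Statement (b) implies (c), by taking $\gamma=1/4$ and $c=3$.

*(a) implies (b).* We may assume that $\gamma<1/2$ and that $n$ is large. Take $r=\lceil n^{\gamma/3}\rceil$. Use a signature scheme with security parameter $\kappa=\lfloor n^{\gamma'}\rfloor$, where $\gamma'>0$ is small enough that verification keys and signatures on messages in $[K]$ have at most $r$ bits. Pad both to exactly $r$ bits, and regard them as elements of $\mathbb F_q^r$.

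The prior is that of Section 2 with two changes. The coefficients of $f$ form a freshly generated verification key, and the secret of block $k$ is a signature on $k$. This prior can be sampled in polynomial time.

There are at least $n/2\ge r(K+1)$ agents whose value is always zero. Read the allocation to $r(K+1)$ of them as a list $(f',\sigma'_1,\dots,\sigma'_K)$ of $r$-bit strings. An outcome is feasible if it sells $\bigcup_{k\in J}B_k(f')$ for some $J\subseteq[K]$, and $\sigma'_k$ is a valid signature on $k$ under $f'$ for every $k\in J$. This can be checked in polynomial time.

The algorithm $A$ interpolates as before, sells the blocks whose reconstructed signatures verify, and records the key and signatures in the allocation. As in Theorem 1, $W(A)\ge\sqrt n/100$.

Given an efficient mechanism, we construct a forger. On receiving a verification key $f$, it draws the erasures, requests signatures for the non-hidden blocks, and shares these signatures honestly. It gives uniform shares to the unerased holders of hidden blocks. The resulting profile is distributed according to the prior, and the forger runs the mechanism on it.

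If the sold set is not ordinary, feasibility implies that $f'=f$ and that the outcome contains a valid signature on the index of a hidden block. That signature was never requested.

Only polynomially many $n$ correspond to each $\kappa$, and the forger can choose among them at random. If (1) failed for infinitely many $n$, it would therefore succeed with non-negligible probability. So (1) holds for all large $n$. The proof of Theorem 1 then bounds the welfare of an $n^{-3}$-admissible mechanism by $70r^2\le n^\gamma$.

*(c) implies (a).* Suppose that one-way functions do not exist, and fix any efficient environment and any $c>0$. Let $F_n$ map the random bits of the corruption experiment in Section 5 to the profile $s$. Invert $F_n$ distributionally and read $(i,t_i)$ from the recovered bits. This gives a polynomial-time repair procedure with any prescribed inverse-polynomial error, for infinitely many $n$.

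Apply Proposition 1 with $\eta=n^{-c}/2$. The factor $1/2$ absorbs the exponentially small error in simulating rational probabilities with fair coins. The resulting efficient mechanism is $n^{-c}$-admissible and has welfare at least $W(A)-n^{-c}$ for infinitely many $n$, so (c) fails. ∎

**Proof of Proposition 1:** Write $\Delta_i(a,b)=U_i(a,b)-U_i(a,a)$ for the gain from misreporting. For each array of multipliers $\lambda_i(a,b)\ge0$, we first construct a mechanism $M_\lambda$ for which $W(M_\lambda)-\langle\lambda,\Delta(M_\lambda)\rangle$ is almost as large as $W(A)$. Put $\Lambda=1+\|\lambda\|$. Norms are $\ell_1$ norms unless marked otherwise.

*Circulations.* For a nonnegative array $d=(d_{i,a})$, define
$$F_i(a,b)=\lambda_i(a,b)\,d_{i,a},\qquad e_i(a)=\sum_bF_i(b,a)-\sum_bF_i(a,b),$$
$$C_i(a,b)=F_i(a,b)+\frac{e_i^+(a)\,e_i^-(b)}{\|e_i^-\|},$$
where the fraction is zero if $e_i=0$. Since $\|e_i^+\|=\|e_i^-\|\le\|F_i\|$, the flow $C_i$ has equal inflow and outflow at every type, and $\|C_i\|\le2\|F_i\|$.

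For a profile $s$, let $w_s(d)$ be the vector giving weight $d_{1,s_1}$ to the action "stop" and weight $C_i(s_i,b)$ to the action "move to $(b,s_{-i})$". All of these quantities are positively homogeneous in $d$.

We use the elementary inequality
$$\Big\|\,\|y\|\,\frac{y'}{\|y'\|}-y\,\Big\|\le2\|y-y'\|\tag{5}$$
for nonnegative vectors, where $0/\|0\|$ may be any probability vector. Suppose that $d$ changes by $\theta$ in norm. Then $F$ changes by at most $\Lambda\theta$, and $e$ by at most $2\Lambda\theta$. By (5), $C-F$ changes by at most twice as much as $e$. Hence $w_s$ changes by at most $6\Lambda\theta$.

*Estimation.* At profile $s$, the ideal array is $d(s)_{i,a}=D(a,s_{-i})$. Let $Z(s)=\|d(s)\|$. In the corruption experiment, $s$ has probability $Z(s)/(nm)$, and the conditional law of $(i,t_i)$ is $d(s)/Z(s)$.

Let $\hat\rho_s$ be the empirical distribution of $N'$ independent runs of $R(s)$. Then
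$$\sum_sE\|Z(s)\hat\rho_s-d(s)\|\le\zeta,\qquad\text{where }\ \zeta=nm\big(2\xi+\sqrt{nm/N'}\big).\tag{6}$$
From now on, $F_i$, $e_i$ and $C_i$ are evaluated at $d(s)$. They depend on $s$ only through $s_{-i}$. Write $w(s)=w_s(d(s))$. Its stopping weight is $D(s)$, and $\sum_s\|w(s)\|\le2\Lambda$.

*The mechanism $M_\lambda$.* Let $X_0=A$. To compute $X_{k+1}(s)$, draw a fresh $\hat\rho_s$ and choose an action with probability proportional to $w_s(\hat\rho_s)$, stopping if this vector is zero. On stopping, return $A(s)$. On moving to $s'$, return $X_k(s')$.

The allocation rule $X$ of $M_\lambda$ is $X_k$ with $k$ uniform on $\{0,\dots,k_0-1\}$. For payments, draw an independent $\hat\rho_s$ at the reported profile $s$. Agent $i$ pays her reported value for the outcome if the excess $e_i(s_i)$ computed from $\hat\rho_s$ is positive, and otherwise pays nothing.

*Welfare balance.* Let $\Psi_k(s,s')=E\sum_jv_j(s_j,X_k(s'))\in[0,n]$, and let $\Psi$ be its average over $k<k_0$. The recursion defining $X_{k+1}$, together with (5) and (6), gives
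$$\sum_s\|w(s)\|\,\Psi_{k+1}(s,s)\ge W(A)+\sum_{s,i,b}C_i(s_i,b)\,\Psi_k(s,(b,s_{-i}))-12n\Lambda\zeta .$$
The average of $\Psi_{k+1}$ over $k<k_0$ differs from $\Psi$ by at most $n/k_0$. Averaging and rearranging, we obtain
$$W(M_\lambda)+\sum_{s,i,b}C_i(s_i,b)\big[\Psi(s,s)-\Psi(s,(b,s_{-i}))\big]\ge W(A)-12n\Lambda\zeta-\frac{2n\Lambda}{k_0}.\tag{7}$$

Fix $i$ and $s_{-i}$. An agent $j\ne i$ contributes $\varphi(s_i)-\varphi(b)$ to the bracket, where $\varphi(a)=Ev_j(s_j,X(a,s_{-i}))$. These contributions sum to zero because $C_i$ is a circulation.

Only agent $i$ remains. Write $\nu(a,b)=Ev_i(a,X(b,s_{-i}))\in[0,1]$. Since $\nu\ge0$, her contribution is at most
$$\sum_{a,b}F_i(a,b)[\nu(a,a)-\nu(a,b)]+\sum_ae_i^+(a)\,\nu(a,a).\tag{8}$$
Expanding the definition of $\Delta$, the contribution of $(i,s_{-i})$ to $-\langle\lambda,\Delta(M_\lambda)\rangle$ is
$$\sum_{a,b}F_i(a,b)[\nu(a,a)-\nu(a,b)]+\sum_ae_i(a)\,Ep_i(a,s_{-i}).\tag{9}$$

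For real numbers $e$ and $\hat e$, we have $0\le e^+-e\,1\{\hat e>0\}\le|e-\hat e|$. Apply this with $\hat e$ computed from $Z(s)\hat\rho_s$; profiles with $Z(s)=0$ contribute nothing. By (6), the sum of (8) over all $(i,s_{-i})$ exceeds the sum of (9) by at most $2\Lambda\zeta$. Thus (7) yields
$$W(M_\lambda)-\langle\lambda,\Delta(M_\lambda)\rangle\ge W(A)-14n\Lambda\zeta-\frac{2n\Lambda}{k_0}.\tag{10}$$

*Training.* Set $\tau=\eta/(4nm)$, $N=\lceil2(n+1)/(\tau\eta^2)\rceil$ and $\lambda^1=0$. In round $j$, sample $t\sim D$ and run $M_{\lambda^j}$ on $t$ and on all its unilateral deviations. The realized gains form an unbiased estimate $\hat\Delta^j$ of $\Delta(M_{\lambda^j})$. It has at most $nm$ nonzero entries, each of magnitude at most 2. Update
$$\lambda^{j+1}=(\lambda^j+\tau\hat\Delta^j)^+.$$

Throughout training, $\Lambda\le1+2nm\tau N$. We can therefore choose polynomial values of $k_0$, $N'$ and $1/\xi$ in advance so that the error in (10) is always at most $\eta/2$. The final mechanism $M$ trains independently of the reports and then runs $M_{\lambda^j}$ for a uniform $j\in[N]$. Its outcomes are answers of $A$, and its payments lie in the stated range.

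Each update satisfies
$$\|\lambda^{j+1}\|_2^2\le\|\lambda^j\|_2^2+2\tau\langle\lambda^j,\hat\Delta^j\rangle+\tau\eta .$$
Summing, taking expectations and using (10),
$$0\le E\|\lambda^{N+1}\|_2^2\le2\tau N\big(W(M)-W(A)+\eta\big)\le2\tau N(n+1).$$
This proves that $W(M)\ge W(A)-\eta$. Finally, $\lambda^{N+1}\ge\tau\sum_j\hat\Delta^j$ coordinatewise, so every entry of $\Delta(M)$ is at most
$$\frac{E\|\lambda^{N+1}\|_2}{\tau N}\le\sqrt{\frac{2(n+1)}{\tau N}}\le\eta .$$
Together with the bounds on payments, this shows that $M$ is $\eta$-admissible. ∎
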